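# Two copies suffice: weak multiplicativity from cross norms, and the entanglement cost of the antisymmetric state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $T\mapsto\|T\otimes\bar T\|_\varepsilon$ is multiplicative on complex tensors, where $\|\cdot\|_\varepsilon$ is the dual of the greatest cross norm. It follows that $h_{\rm Sep}(M^{\otimes n})\le h_{\rm Sep}(M)^{n/2}$ for every $0\le M\le 1$. This settles the weak multiplicativity problem with the optimal exponent. We also prove Hastings' two-letter additivity conjecture for Rényi orders $2,3,\dots,\infty$, and show that the antisymmetric state costs exactly one ebit in every dimension. Finally, we compute the regularized relative entropy of entanglement of all Werner states and prove that this measure is faithful in trace distance with no dependence on dimension.

## 1. Problems and results

All Hilbert spaces are complex and finite-dimensional, with fixed bases. A bar denotes entrywise conjugation. Logarithms are natural.

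### Cross norms

Rudolph [1] proposed measuring entanglement by the greatest cross norm
$$\|\rho\|_\gamma=\inf\Big\{\sum_i\prod_j\|u_i^{(j)}\|_1:\ \rho=\sum_i u_i^{(1)}\otimes\dots\otimes u_i^{(k)}\Big\}.$$
The factors need not be positive, so a question about states becomes a question about a tensor norm. We apply this idea, in dual form, to many copies.

For $T\in H_1\otimes\dots\otimes H_k$, the injective norm is
$$\|T\|_\varepsilon=\max_{\|a_j\|=1}|\langle a_1\otimes\dots\otimes a_k,T\rangle|.$$
Tensors are multiplied leg by leg: if $U\in\bigotimes_jK_j$, then $T\otimes U\in\bigotimes_j(H_j\otimes K_j)$. Clearly $\|T\otimes U\|_\varepsilon\ge\|T\|_\varepsilon\|U\|_\varepsilon$ and $\|\bar T\|_\varepsilon=\|T\|_\varepsilon$.

An operator $M$ on $k$ parties is a tensor with $2k$ legs. The extreme points of the trace-norm ball have rank one, so $\|M\|_\varepsilon$ is the dual of Rudolph's norm. For $M\ge0$, Cauchy–Schwarz gives
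$$\|M\|_\varepsilon=h(M):=\max_{\sigma\text{ separable}}\operatorname{Tr}M\sigma .$$
This is $h_{\rm Sep}(M)$. For $0\le M\le1$ it is the best probability with which $k$ unentangled provers pass the test $M$.

For a channel $\mathcal N$, put $\nu_p(\mathcal N)=\max_\rho\|\mathcal N(\rho)\|_p$. Let $E_R(\rho)=\min_{\sigma\text{ separable}}D(\rho\|\sigma)$ and $E_R^\infty(\rho)=\lim_n E_R(\rho^{\otimes n})/n$. The entanglement cost is $E_C(\rho)=\lim_nE_F(\rho^{\otimes n})/n$, where $E_F$ is the entanglement of formation [2]. One has $E_C\ge E_R^\infty$.

### Previous results

The following are the best results I know of.

**Weak multiplicativity.** Neither $h$ nor $\nu_p$ is multiplicative [3, 4]. Montanaro [5] asked whether $\nu_p(\mathcal N^{\otimes n})\le\nu_p(\mathcal N)^{n/2}$ always holds, or whether no universal positive exponent exists. The case $p=\infty$ is parallel repetition for two unentangled provers.

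- Montanaro proved exponent $1/2-o(1)$ for random channels at $p=\infty$.
- Harrow and Montanaro [6] proved multiplicativity of $h$ for separable $M$. They amplified QMA(2) by changing the verifier.
- For a general bipartite test with $h(M)\le1-\delta$, Lancien and Winter [7] proved $h(M^{\otimes n})\le(1-\delta^2/(5\|M\|_2^2))^n$. This rate can vanish as the dimension grows.

**Two-letter additivity.** After disproving additivity of the minimum output von Neumann entropy, Hastings [8] conjectured that additivity holds for channels of the form $\mathcal N\otimes\bar{\mathcal N}$.

**Faithfulness.** The lower bounds on $E_R^\infty$ and $E_C$ of Piani [9] and of Brandão, Christandl and Yard [10] use restricted measurements. In trace distance they lose a power of the dimension.

**Werner states.** Let $F$ be the swap on $\mathbb C^d\otimes\mathbb C^d$ and $P_\pm=(1\pm F)/2$. Put $\alpha_d=P_-/\operatorname{Tr}P_-$ and $\rho_w=w\alpha_d+(1-w)P_+/\operatorname{Tr}P_+$.

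- Yura [11] proved $E_C(\alpha_3)=\log2$.
- Christandl, Schuch and Winter [12] proved $E_C(\alpha_d)\ge\log\frac43$ and $E_R^\infty(\alpha_d)\ge\frac12\log\frac43$. They left open whether $E_C(\alpha_d)=\log 2$.
- The two-copy calculation of Vollbrecht and Werner [13] gives $E_R^\infty(\alpha_d)\le\frac12\log\frac{2d}{d-1}$.

### New results

Define $q(T)=\|T\otimes\bar T\|_\varepsilon$. Note that $\|T\|_\varepsilon^2\le q(T)$.

**Theorem 1.** For all tensors $T,U$ with the same number of legs, $q(T\otimes U)=q(T)q(U)$. Hence
$$\|T_1\otimes\dots\otimes T_n\|_\varepsilon\le\prod_iq(T_i)^{1/2}.$$
If $T$ has real entries, then $\lim_n\|T^{\otimes n}\|_\varepsilon^{1/n}=\|T\otimes T\|_\varepsilon^{1/2}$.

**Theorem 2 (parallel repetition).** For positive semidefinite operators on any number of parties,
$$h(M_1\otimes\dots\otimes M_n)\le\prod_ih(M_i\otimes\bar M_i)^{1/2}\le\prod_ih(M_i^2)^{1/2}.$$
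In particular, $h(M^{\otimes n})\le h(M)^{n/2}$ for $0\le M\le1$, and the exponent $1/2$ is optimal. If also $h(M)\le s<t\le 1$, unentangled provers pass at least $tn$ of $n$ parallel tests with probability at most $e^{-nD(t\|s)/2}$. Here $D(t\|s)$ is the binary relative entropy.

**Theorem 3 (channels).** For $p\in\{2,3,\dots\}\cup\{\infty\}$ and all channels $\mathcal N_i$,
$$\nu_p\Big(\bigotimes_i(\mathcal N_i\otimes\bar{\mathcal N}_i)\Big)=\prod_i\nu_p(\mathcal N_i\otimes\bar{\mathcal N}_i),\qquad \nu_p\Big(\bigotimes_i\mathcal N_i\Big)\le\prod_i\nu_p(\mathcal N_i)^{1/2}.$$
For every real $p>1$, the inequality holds with $1/2$ replaced by $\frac{1-1/p}{2(1-1/\lceil p\rceil)}$.

**Theorem 4 (faithfulness).** Let $\Delta=\min_{\sigma\text{ separable}}\frac12\|\rho-\sigma\|_1$. Then
$$E_R(\rho^{\otimes n})\ge n\Delta^2,\qquad\|\rho^{\otimes n}\|_\gamma\ge e^{n\Delta^2}.$$
For bipartite states, $E_C\ge E_R^\infty\ge\Delta^2$. The constant $1$ in the last inequality is optimal.

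**Theorem 5 (Werner states).** Let $d\ge2$ and $a=\frac{d-1}{2d}$.

1. $E_F(\alpha_d^{\otimes n})=n\log2$ for all $n$. Hence $E_C(\alpha_d)=\log2$, one ebit.
2. For $w\ge\frac12$, $E_R^\infty(\rho_w)=G(w)$, where $G$ is the convex envelope on $[0,1]$ of $\min\{D(w\|\frac12),\frac12D(w\|a)\}$. In particular, $E_R^\infty(\alpha_d)=\frac12\log\frac{2d}{d-1}$.

For $w\le\frac12$ the state $\rho_w$ is separable.

The proof of Theorem 1 has two ingredients. A reflection inequality bounds the contribution of any subset of the copies. A structural lemma then finds a subset of linear size on which the optimizing vectors can be made uncorrelated at little cost.

## 2. A reflection inequality

This is the Cauchy–Schwarz argument familiar from reflection positivity [14].

**Lemma 6.** Let $T\in\bigotimes_jH_j$ and $U\in\bigotimes_jK_j$.

(a) For all states $\tau_j$ on $H_j$, we have $\langle T|\bigotimes_j\sqrt{\tau_j}|T\rangle\le q(T)$.

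(b) If $a_j\in H_j\otimes K_j$ are unit vectors with marginals $\tau_j$ on $H_j$, then
$$|\langle a_1\otimes\dots\otimes a_k,T\otimes U\rangle|^2\le\langle T|\textstyle\bigotimes_j\sqrt{\tau_j}|T\rangle\;q(U).$$

*Proof.* (a) Write $\sqrt{\tau_j}=\sum_rs_{j,r}|e_{j,r}\rangle\langle e_{j,r}|$. For a multi-index $\mathbf r$, put $s_{\mathbf r}=\prod_js_{j,r_j}$ and $t_{\mathbf r}=\langle\bigotimes_je_{j,r_j},T\rangle$. The vectors $b_j=\sum_rs_{j,r}e_{j,r}\otimes\bar e_{j,r}$ have norm one, and
$$\langle T|\textstyle\bigotimes_j\sqrt{\tau_j}|T\rangle=\sum_{\mathbf r}s_{\mathbf r}|t_{\mathbf r}|^2=\langle\bigotimes_jb_j,T\otimes\bar T\rangle\le q(T).$$

(b) Take Schmidt decompositions $a_j=\sum_rs_{j,r}e_{j,r}\otimes f_{j,r}$, and put $u_{\mathbf r}=\langle\bigotimes_jf_{j,r_j},U\rangle$. The left side is
$$\Big|\sum s_{\mathbf r}t_{\mathbf r}u_{\mathbf r}\Big|^2\le\Big(\sum s_{\mathbf r}|t_{\mathbf r}|^2\Big)\Big(\sum s_{\mathbf r}|u_{\mathbf r}|^2\Big).$$
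Apply (a) to the second factor. ∎

## 3. Every state has a large, nearly product marginal

Let $\operatorname{Fid}(\rho,\tau)=\operatorname{Tr}(\sqrt\tau\rho\sqrt\tau)^{1/2}$. This is monotone in $\rho$, and $\operatorname{Fid}(\rho,\tau)^2\ge e^{-D(\rho\|\tau)}$ for states.

We use the Alicki–Fannes–Winter inequality [15]. If $\dim A=d$ and $\frac12\|\omega_{AB}-\omega'_{AB}\|_1\le t\le1$, then
$$|H(A|B)_\omega-H(A|B)_{\omega'}|\le\beta(t):=2t\log d+(1+t)\log(1+t)-t\log t.\tag{1}$$
The function $\beta$ is increasing and concave, and tends to $0$ as $t\to0$.

**Lemma 7.** For every $d$ and $\delta>0$ there is $c=c(d,\delta)>0$ with the following property. For every $n\ge1$ and every state $\rho$ on $(\mathbb C^d)^{\otimes n}$, there are a set $Q\subseteq[n]$ and one-site states $\tau_i$ such that
$$|Q|\ge cn,\qquad\operatorname{Fid}\Big(\rho_Q,\bigotimes_{i\in Q}\tau_i\Big)\ge e^{-\delta|Q|}.$$

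We remove correlations by conditioning on a few measurements, following Raghavendra–Tan [16] and Brandão–Harrow [17]. The additional difficulty is to decouple a site from a quantum block of linear size. Steps 1 and 2 do this by a site-by-site comparison, in the spirit of classical comparisons between erasure channels and noisy channels [18].

*Proof.* Assume $d\ge2$. Fix Hermitian $d\times d$ matrices $B_1,\dots,B_{d^2}$ with $\operatorname{Tr}B_aB_b=\delta_{ab}$. Then $\|B_a\|_\infty\le1$ and $\|B_a\|_1\le\sqrt d$.

Fix a finite POVM $(E_y)_{y\in Y}$ spanning the Hermitian matrices. Write $B_a=\sum_yb_a(y)E_y$ with real coefficients, and set $C=\max_y\sum_ab_a(y)^2$. Choose $\eta\in(0,1)$, then $K$, then an integer $L$, so that
$$2\beta(\eta)+\eta\log|Y|\le\delta/2,\qquad K=\max(1,dC/\eta),\qquad d^{5/2}/\sqrt L\le\eta.\tag{2}$$
These constants depend only on $d$ and $\delta$.

Let $\mathcal D(X)=(1-\eta)X+\eta\operatorname{Tr}(X)\,1/d$, and put $\sigma=\mathcal D^{\otimes n}(\rho)$. Measuring the sites of a set $P$ in $\sigma$ gives an outcome $y\in Y^P$ with probability $\pi(y)$, and a conditional state $\sigma^y$ on the other sites. For a family $X=(X_y)$ of operators on those sites, write
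$$\langle X\rangle_P=\sum_y\pi(y)\operatorname{Tr}\sigma^yX_y .$$

For a site $i$ and disjoint sets $P,Q\subseteq[n]\setminus\{i\}$, define the prediction error
$$e_{i,a}(P,Q)=\min_X\big\langle(B_a^{(i)}-X)^2\big\rangle_P\in[0,1].$$
The minimum is over families of Hermitian operators acting on $Q$. This is a least-squares problem for the positive semidefinite form $\operatorname{Re}\langle XX'\rangle_P$.

**Step 1: measuring one site.** Fix $i,a$, and write $e=e_{i,a}$ and $B=B_a^{(i)}$. We claim that for $j\notin P\cup Q\cup\{i\}$,
$$0\le e(P,Q)-e(P,Q\cup j)\le K\,[e(P,Q)-e(P\cup j,Q)].\tag{3}$$

Let $X$ be optimal for $(P,Q)$, and let $X+Z$ be optimal for $(P,Q\cup j)$. The residual $B-X-Z$ is orthogonal to $Z$, so
$$g:=e(P,Q)-e(P,Q\cup j)=\langle Z^2\rangle_P=\operatorname{Re}\langle(B-X)Z\rangle_P.$$

Expand $Z=\sum_rB_r^{(j)}\otimes Z_r$, where the $Z_r$ are Hermitian families on $Q$. Site $j$ has been depolarized, so $\sigma^y\ge(\eta/d)\,1_j\otimes\operatorname{Tr}_j\sigma^y$. Hence $g\ge(\eta/d)\langle\sum_rZ_r^2\rangle_P$.

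Now measure site $j$ as well, with outcome $y_j$, and put $\hat Z=\sum_rb_r(y_j)Z_r$. The definition of $b_r$ gives
$$\operatorname{Re}\langle(B-X)\hat Z\rangle_{P\cup j}=g.$$
By Cauchy–Schwarz, $\hat Z^2\le C\sum_rZ_r^2$, so $\langle\hat Z^2\rangle_{P\cup j}\le Kg$. The predictor $X+\hat Z/K$ therefore has error at most $e(P,Q)-2g/K+g/K$. This proves (3).

**Step 2: choosing a scale.** Independently place each site in $P$ with probability $u$, in $Q$ with probability $s$, and otherwise in neither. Set
$$f(u,s)=\frac1n\sum_{i,a}\mathbb E\,e_{i,a}(P\setminus i,Q\setminus i)\in[0,d^2].$$
This is a polynomial in $u$ and $s$. Writing $P'=P\setminus\{i,j\}$ and $Q'=Q\setminus\{i,j\}$, differentiation gives
$$-\partial_sf=\frac1n\sum_{i,a}\sum_{j\ne i}\mathbb E\,[e_{i,a}(P',Q')-e_{i,a}(P',Q'\cup j)].$$
The formula for $-\partial_uf$ is the same, with $j$ added to $P'$ instead.

By (3), $K\partial_uf\le\partial_sf$. Integrating along $t\mapsto(u+Kt,s-t)$ yields
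$$f(u+Ks,0)\le f(u,s)\qquad\text{whenever }u+Ks\le1.\tag{4}$$

Put $u_\ell=(1+K/\eta)^{\ell-L}$ for $0\le\ell\le L$. By telescoping, some $\ell<L$ satisfies $f(u_\ell,0)-f(u_{\ell+1},0)\le d^2/L$. From now on fix $u=u_\ell$ and $s=u/\eta$. Then $s\ge u_0$ and $u+Ks=u_{\ell+1}\le 1$. So (4) gives
$$f(u,0)-f(u,s)\le d^2/L.\tag{5}$$

**Step 3: decoupling one site.** Fix $i$ and disjoint sets $P,Q$ not containing $i$. Expand
$$\Gamma^y:=\sigma^y_{iQ}-\sigma_i^y\otimes\sigma_Q^y=\sum_aB_a\otimes\Gamma_a^y,$$
and put $t_a=\mathbb E_y\|\Gamma_a^y\|_1$.

The optimal predictor of $B_a^{(i)}$ for $(P,\emptyset)$ is the scalar $m_y=\operatorname{Tr}B_a\sigma^y_i$. With $Z_y=\operatorname{sign}\Gamma_a^y$, we have $\langle(B_a^{(i)}-m)Z\rangle_P=t_a$ and $Z^2\le1$. The predictor $m+t_aZ$ then shows that
$$t_a^2\le e_{i,a}(P,\emptyset)-e_{i,a}(P,Q).$$

Average over uniform $i$ and the random sets $P\setminus i$ and $Q\setminus i$. By Cauchy–Schwarz, (5) and (2),
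$$\mathbb E\|\Gamma^y\|_1\le\sqrt d\;\mathbb E\sum_at_a\le d^{3/2}\Big(\mathbb E\sum_at_a^2\Big)^{1/2}\le\eta.$$
By (1) and concavity, the mutual information satisfies, under the same average,
$$\mathbb E\,I(i:Q\setminus i)_{\sigma^y}\le\beta(\eta).\tag{6}$$

**Step 4: total correlation.** For a state $\omega$ on $Q$, let
$$\mathrm{TC}(\omega)=\sum_{i\in Q}H(\omega_i)-H(\omega)=D\Big(\omega\Big\|\bigotimes_{i\in Q}\omega_i\Big).$$
The chain rule and strong subadditivity give $\mathrm{TC}(\omega)\le\sum_{i\in Q}I(i:Q\setminus i)_\omega$. The event $i\in Q$ has probability $s$ and is independent of the assignment of the other sites. So (6) gives
$$\mathbb E\,\mathrm{TC}(\sigma_Q^y)\le sn\beta(\eta).$$

We now remove the noise. Measure the sites of $P$ in $\rho$ with the POVM $(\mathcal D(E_y))_{y\in Y}$. The outcome law is again $\pi$, and the conditional states $\rho^y$ satisfy $\sigma_Q^y=\mathcal D^{\otimes Q}(\rho_Q^y)$.

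The channel $\mathcal D$ does not decrease one-site entropies. Applied to one site of a joint state, it moves that state by at most $\eta$ in trace distance and fixes the marginal of the other sites. By (1), it changes the joint entropy by at most $\beta(\eta)$. Hence
$$\mathrm{TC}(\rho_Q^y)\le\mathrm{TC}(\sigma_Q^y)+|Q|\beta(\eta).$$

Let $R=\mathrm{TC}(\rho^y_Q)-\log\pi(y)\ge0$. Since $\mathbb E|Q|=sn$ and $\mathbb E|P|=\eta sn$,
$$\mathbb ER\le sn\big(2\beta(\eta)+\eta\log|Y|\big)\le\delta sn/2.$$
So some realization $(P,Q,y)$ has $\delta|Q|-R\ge\delta sn/2$. For this realization, $|Q|\ge u_0n/2$ and $R\le\delta|Q|$.

Take $\tau=\bigotimes_{i\in Q}\rho_i^y$. Since $\rho_Q\ge\pi(y)\rho_Q^y$,
$$\operatorname{Fid}(\rho_Q,\tau)^2\ge\pi(y)\,e^{-\mathrm{TC}(\rho_Q^y)}=e^{-R}\ge e^{-\delta|Q|}.$$
The lemma follows with $c=u_0/2$. ∎

## 4. Proof of Theorem 1

Let $T\ne0$ and put $q_n=q(T^{\otimes n})$. This sequence is supermultiplicative and satisfies $q_n\le\|T\|_2^{2n}$. By Fekete's lemma,
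$$\lambda:=\lim_nq_n^{1/n}=\sup_nq_n^{1/n}<\infty.$$
We show that $\lambda\le q(T)$.

Let $W_n=T^{\otimes n}\otimes\bar T^{\otimes n}$, so that $\|W_n\|_\varepsilon=q_n$. Its $j$-th leg is $H_j^{\otimes n}\otimes H_j^{\otimes n}$. Call the first $n$ factors of each leg its *sites*.

**Claim.** Let $0\le j\le k$ and $\delta>0$. There is $c>0$ such that, for every $n$, there are a set $S\subseteq[n]$ with $|S|\ge cn$ and unit vectors $a_1,\dots,a_k$ satisfying:

- $|\langle a_1\otimes\dots\otimes a_k,W_n\rangle|\ge e^{-\delta|S|}q_n$;
- for each $l\le j$, the marginal of $a_l$ on $S$ is a product of one-site states.

*Proof of the claim.* We use induction on $j$. For $j=0$, take $S=[n]$ and optimal vectors.

For $j\ge1$, let $c_1=c(\dim H_j,\delta/2)$ be the constant of Lemma 7. Apply the claim for $j-1$ with $c_1\delta/2$ in place of $\delta$. Contracting $W_n$ with all $a_l$ for $l\ne j$ gives a vector $v$ with $\|v\|\ge e^{-c_1\delta|S|/2}q_n$.

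Apply Lemma 7 to the marginal of $v/\|v\|$ on $S$. It gives $S'\subseteq S$ with $|S'|\ge c_1|S|$, and a product state $\tau$ on $S'$. By Uhlmann's theorem, there is a unit vector $a_j'$ with marginal $\tau$ on $S'$ such that
$$|\langle a_j',v\rangle|\ge e^{-\delta|S'|/2}\|v\|\ge e^{-\delta|S'|}q_n.$$
The purifying space is large enough because it contains the last $n$ factors of the leg.

Replace $a_j$ by $a_j'$ and $S$ by $S'$. The marginals of $a_1,\dots,a_{j-1}$ on $S'$ are still products. This proves the claim.

Use the claim with $j=k$, and put $m=|S|$. Let $\bigotimes_{i\in S}\tau_{j,i}$ be the marginal of $a_j$ on $S$. Split $W_n=T^{\otimes S}\otimes W'$, where $W'=T^{\otimes(n-m)}\otimes\bar T^{\otimes n}$. Reordering copies shows that $q(W')=q_{2n-m}\le\lambda^{2n-m}$. Lemma 6 gives
$$e^{-2\delta m}q_n^2\le q(W')\prod_{i\in S}\langle T|\textstyle\bigotimes_j\sqrt{\tau_{j,i}}|T\rangle\le\lambda^{2n-m}q(T)^m.$$
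Take logarithms and use $m\ge cn$ and $q_n\le\lambda^n$:
$$\log\lambda-\log q(T)\le2\delta+\frac2c\Big(\log\lambda-\frac1n\log q_n\Big).$$
Let $n\to\infty$ and then $\delta\to0$. This gives $\lambda\le q(T)$, so $q(T^{\otimes n})=q(T)^n$ for all $n$.

For two tensors, apply Lemma 6 to $T\otimes\bar T$ and $U\otimes\bar U$:
$$q(T\otimes U)^2\le q(T\otimes\bar T)\,q(U\otimes\bar U)=q(T^{\otimes2})\,q(U^{\otimes2})=q(T)^2q(U)^2.$$
The reverse inequality is supermultiplicativity. The remaining assertions follow from $\|\cdot\|_\varepsilon^2\le q$ and supermultiplicativity. ∎

## 5. Tests, channels and faithfulness

### Proof of Theorem 2

The first inequality is Theorem 1 applied to the tensors $M_i$.

For the second, Lemma 6(b) with $U=\bar T$ shows that $q(T)$ equals the maximum of the left side of Lemma 6(a). For $T=M$ this reads
$$h(M\otimes\bar M)=\max_{\sigma,\sigma'}\operatorname{Tr}\big(M\sqrt\sigma M\sqrt{\sigma'}\big),$$
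where $\sigma,\sigma'$ range over product states. The trace is at most $\|\sqrt\sigma M\|_2\|M\sqrt{\sigma'}\|_2\le h(M^2)$. If $0\le M\le1$, then $h(M^2)\le h(M)$.

Optimality follows from the known antisymmetric example (see [5]). One has $h(P_-)=\frac12$. If each party maximally entangles its own two copies, one obtains $h(P_-^{\otimes2})\ge\frac{d-1}{2d}$, which tends to $\frac12$.

For the threshold bound, let $N$ be the number of tests passed. For $z\ge1$ put $M_z=1+(z-1)M$. Then $M_z^2\le1+(z^2-1)M$, so
$$\mathbb Ez^N\le h(M_z^{\otimes n})\le(1-s+sz^2)^{n/2}.$$
Markov's inequality gives $\Pr(N\ge tn)\le[z^{-2t}(1-s+sz^2)]^{n/2}$. The infimum over $z\ge1$ is $e^{-nD(t\|s)/2}$. ∎

### Proof of Theorem 3

By Stinespring's theorem, $\mathcal N(|x\rangle\langle x|)=V(x)V(x)^*$, where $V$ is a linear isometry into a space of matrices with the Hilbert–Schmidt norm. Thus $\nu_p(\mathcal N)=\max_{\|x\|=1}\|V(x)\|_{2p}^2$.

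For integer $p$, let $T_{\mathcal N}$ be the coefficient tensor of the $2p$-linear form
$$(x_1,y_1,\dots,x_p,y_p)\mapsto\operatorname{Tr}\big[V(x_1)V(\bar y_1)^*\cdots V(x_p)V(\bar y_p)^*\big].$$
Hölder's inequality gives $\|T_{\mathcal N}\|_\varepsilon\le\nu_p(\mathcal N)^p$. Equality is attained when all $x_r$ and $\bar y_r$ equal an optimal input. For $p=\infty$, use instead the form $(x,y,z)\mapsto y^{\mathsf T}V(x)z$, whose norm is $\nu_\infty(\mathcal N)^{1/2}$.

In both cases, $T_{\mathcal N\otimes\mathcal N'}=T_{\mathcal N}\otimes T_{\mathcal N'}$ and $T_{\bar{\mathcal N}}=\overline{T_{\mathcal N}}$. Theorem 1 now gives the stated identity, and also
$$\nu_p\Big(\bigotimes_i\mathcal N_i\Big)^2\le\prod_i\nu_p(\mathcal N_i\otimes\bar{\mathcal N}_i).$$

The stated inequality then follows from the known bound $\nu_p(\mathcal N\otimes\mathcal N')\le\nu_p(\mathcal N)$, whose proof we recall. For a unit vector $x$, the matrix $W=(V\otimes V')(x)$ has blocks $V(x_{rs})$ with $\sum_{r,s}\|x_{rs}\|^2=1$. Split $WW^*$ into a sum over block columns $W_s$, and then split each $W_s^*W_s$ into a sum over blocks. The triangle inequality for the Schatten $p$-norm gives
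$$\|W\|_{2p}^2\le\sum_{r,s}\|V(x_{rs})\|_{2p}^2\le\nu_p(\mathcal N).$$

For real $p>1$, put $m=\lceil p\rceil$ and $\theta=(1-1/p)/(1-1/m)$. Every state satisfies $\|\omega\|_m\le\|\omega\|_p\le\|\omega\|_m^\theta$. The inequality for $m$ therefore gives exponent $\theta/2$ for $p$. ∎

### Proof of Theorem 4

For $M>0$, measuring in its eigenbasis and using the Gibbs variational principle gives $D(\rho\|\sigma)\ge\operatorname{Tr}\rho\log M-\log\operatorname{Tr}\sigma M$. Duality gives $\|\rho\|_\gamma\ge\operatorname{Tr}(\rho M)/h(M)$, and Jensen's inequality gives $\log\operatorname{Tr}\rho M\ge\operatorname{Tr}\rho\log M$. Apply these to $\rho^{\otimes n}$ and $M^{\otimes n}$. By Theorem 2,
$$\frac1n\min\big\{E_R(\rho^{\otimes n}),\ \log\|\rho^{\otimes n}\|_\gamma\big\}\ge\operatorname{Tr}\rho\log M-\frac12\log h(M\otimes\bar M).\tag{7}$$

By the minimax theorem there is $0\le A\le1$ with $\operatorname{Tr}\rho A=h(A)+\Delta$. Take $M=e^{2\Delta A}$. Hoeffding's lemma states that $\log\mathbb Ee^{\theta X}\le\theta\,\mathbb EX+\theta^2/8$ for a random variable $X\in[0,1]$. Hence
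$$\log h(M\otimes\bar M)\le\log h(M^2)\le4\Delta\,h(A)+2\Delta^2.$$
So the right side of (7) is at least $\Delta^2$.

For optimality, take $\rho_w$ with $w>\frac12$. Then $\Delta=w-\frac12$, because $\rho_{1/2}$ is separable and $h(P_-)=\frac12$. Theorem 5(2), proved below, gives $E_R^\infty(\rho_w)\le\frac12D(w\|a)$. As $d\to\infty$ this tends to $\frac12D(w\|\frac12)=\Delta^2+O(\Delta^4)$. ∎

## 6. Proof of Theorem 5

On two copies, let $F_i$ swap $A_i$ and $B_i$.

### Entanglement cost

Let $\mathcal N$ be the partial trace restricted to the antisymmetric subspace. Then $\bar{\mathcal N}=\mathcal N$. We first show that $\nu_2(\mathcal N\otimes\mathcal N)\le\frac12$.

Let $\psi$ be a unit vector in the range of $\Pi=P_-\otimes P_-$. Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of its marginal on $A_1A_2$. Fu, Gao and Park [19] proved that
$$t:=\mu_1+\mu_2\le\tfrac12.\tag{8}$$

Here is a short version of their proof. Since $F_1F_2\psi=\psi$, Takagi's factorization gives $\psi=\sum_i\sqrt{\mu_i}\,v_i\otimes v_i$ with orthonormal $v_i$. Let $\phi$ be the sum of the first two terms. Then $\phi=x\otimes y+y\otimes x$, where
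$$x,y=\big(\mu_1^{1/4}v_1\pm \mathrm i\,\mu_2^{1/4}v_2\big)/\sqrt2.$$
It follows that $\langle\phi|F_1|\phi\rangle=2\langle x\otimes y|F_1+F_2|x\otimes y\rangle$. This is nonnegative, since each term is the trace of a product of two positive marginals. Therefore
$$t^2=|\langle\psi,\Pi\phi\rangle|^2\le\|\Pi\phi\|^2=\tfrac12\big(t-\langle\phi|F_1|\phi\rangle\big)\le t/2,$$
which proves (8).

If $\mu_1\le\frac14$, then $\sum_i\mu_i^2\le\frac14$. Otherwise $\frac14<\mu_1\le\frac12$, and (8) gives
$$\sum_i\mu_i^2\le\mu_1^2+(\tfrac12-\mu_1)(1-\mu_1)=\tfrac14+2(\mu_1-\tfrac14)(\mu_1-\tfrac12)\le\tfrac14.$$
Thus $\nu_2(\mathcal N\otimes\mathcal N)\le\frac12$. By the identity in Theorem 3,
$$\nu_2(\mathcal N^{\otimes n})^2\le\nu_2(\mathcal N^{\otimes 2n})=\nu_2(\mathcal N\otimes\mathcal N)^n\le2^{-n}.$$

Since $H(\omega)\ge-\log\operatorname{Tr}\omega^2$, every unit vector in the support of $\alpha_d^{\otimes n}$ has entanglement entropy at least $n\log2$. Hence $E_F(\alpha_d^{\otimes n})\ge n\log2$. Equality holds because $\alpha_d$ is a mixture of the singlets $(|ij\rangle-|ji\rangle)/\sqrt2$.

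### Relative entropy: lower bound

The Legendre transforms of $D(\cdot\|\frac12)$ and $\frac12D(\cdot\|a)$ are
$$\Lambda_1(\theta)=\log\frac{1+e^\theta}2,\qquad\Lambda_2(\theta)=\frac12\log(1-a+ae^{2\theta}).$$
Thus $G(w)=\sup_\theta[\theta w-\max\{\Lambda_1(\theta),\Lambda_2(\theta)\}]$. For $w\ge\frac12$ we may restrict to $\theta\ge0$, since $\Lambda_1(\theta)\ge\theta/2$.

Let $M=P_++e^\theta P_-=u1-vF$, where $u=(e^\theta+1)/2$ and $v=(e^\theta-1)/2\ge0$. Take unit vectors on $A_1A_2$ and $B_1B_2$, with $d\times d$ coefficient matrices $X$ and $Y$. In their product state,
$$z:=\langle F_1F_2\rangle=|\operatorname{Tr}X^*Y|^2\in[0,1],\qquad\langle F_1\rangle=\|X^*Y\|_2^2\ge z/d.$$
Likewise $\langle F_2\rangle\ge z/d$. Hence
$$\langle M\otimes M\rangle\le u^2+z(v^2-2uv/d).$$
The right side is affine in $z$. It equals $e^{2\Lambda_1(\theta)}$ at $z=0$ and $e^{2\Lambda_2(\theta)}$ at $z=1$. Since $M$ is real and $\operatorname{Tr}\rho_w\log M=\theta w$, inequality (7) gives $E_R^\infty(\rho_w)\ge G(w)$.

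### Relative entropy: upper bound

As in [13], take maximally entangled states on $A_1A_2$ and on $B_1B_2$, and twirl each copy independently by $U\otimes U$. Here $\langle F_i\rangle=1/d$ and $\langle F_1F_2\rangle=1$. The result is therefore the separable state
$$\omega=a\,\rho_1\otimes\rho_1+(1-a)\,\rho_0\otimes\rho_0.$$

Choose $\kappa,x,y\in[0,1]$ such that
$$w=(1-\kappa)x+\kappa y,\qquad G(w)=(1-\kappa)D(x\|\tfrac12)+\tfrac\kappa2D(y\|a).$$
Write $n=r+2m$ with $r\ge1$ and $2m=\kappa n+O(1)$. Let $\sigma_n$ be the average of $\rho_{1/2}^{\otimes r}\otimes\omega^{\otimes m}$ over permutations of the copies. This state is separable.

Both $\sigma_n$ and $\rho_w^{\otimes n}$ are mixtures of the mutually orthogonal states $\bigotimes_i\rho_{b_i}$, $b\in\{0,1\}^n$, with weights depending only on $\sum_ib_i$. Under $\sigma_n$, this sum is distributed as $N=\mathrm{Bin}(r,\frac12)+2\,\mathrm{Bin}(m,a)$, with independent summands. Consequently
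$$D(\rho_w^{\otimes n}\|\sigma_n)\le\mathbb E_{\ell\sim\mathrm{Bin}(n,w)}\big[-\log\Pr(N=\ell)\big].$$

Since $r\ge1$, every $\ell\in\{0,\dots,n\}$ has $\Pr(N=\ell)\ge e^{-O(n)}$. If $\ell=wn+o(n)$, write $\ell=\ell_1+2\ell_2$ with integers $\ell_1=xr+o(n)$ in $[0,r]$ and $\ell_2=ym+o(n)$ in $[0,m]$. Stirling's formula gives
$$-\log\Pr(N=\ell)\le rD(x\|\tfrac12)+mD(y\|a)+o(n)=nG(w)+o(n).$$
By the law of large numbers, $E_R^\infty(\rho_w)\le G(w)$.

Finally, $G(1)=\min\{\log2,\frac12\log\frac1a\}=\frac12\log\frac{2d}{d-1}$. ∎

## 7. What is not proved

Hastings' original conjecture concerns the von Neumann entropy, and it is not settled here. For non-integer $p$, Theorem 3 gives a universal positive exponent but not the exponent $1/2$. The argument represents $\nu_p$ as an injective norm only when $p$ is an integer or infinite.
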